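\documentclass[10pt, a4paper, reqno, oneside]{amsart}

\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\gP}{\mathbf{g}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\On}{\mathsf{O}(n)}

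\title{Collapsed Type I ancient Ricci flows have toral symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every collapsed, complete, Type I ancient solution to the Ricci flow is invariant, on a finite cover, under the action of a torus. The dimension is arbitrary, and we assume neither a sign on the curvature nor any initial symmetry. On a simply connected manifold, the torus accounts for all of the collapse outside a set of times of small logarithmic density. We also show that the universal cover of any complete Type I ancient solution is the product of a Euclidean space and a solution with compact isometry group.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of the Ricci flow are modeled on {\it ancient} solutions, those that have existed for an infinite amount of time. Such solutions often possess symmetries that were not imposed on them. This is known for compact surfaces \cite{DHS12}, for three-dimensional $\kappa$-solutions \cite{Bre20, BK21, BDS21} and for three-dimensional steady solitons \cite{Lai22}, among others. The proofs rely on positive curvature and on detailed knowledge of the asymptotic geometry. \smallskip

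In this paper, we show that collapse alone forces symmetry on Type I solutions. By a {\it Type I ancient solution} we mean a Ricci flow $g(t)$ of complete metrics on a connected manifold $M^n$, $n \geq 2$, such that
\begin{equation} \label{eq:typeI}
|\Rm(g(t))|_{g(t)} \leq \frac{\Lambda}{|t|} \quad \text{for all } t \in (-\infty,-1] \, .
\end{equation}
We write $\bar g(t) \coloneqq \frac1{|t|}g(t)$. The solution is {\it $\kappa$-non-collapsed} if a $g(t)$-ball $B$ of any radius $r$ has volume at least $\kappa r^n$ whenever $|\Rm| \leq r^{-2}$ on $B \times [t-r^2,t]$. It is {\it collapsed} if this fails for every $\kappa>0$. Equivalently, the injectivity radius of $\bar g(t)$ at a fixed point tends to zero as $t \to -\infty$ (see Lemma \ref{lem:standard}).

Non-collapsed Type I solutions are asymptotic to gradient shrinking solitons \cite{Nab10, CZ11}. Collapsed ones exist in abundance \cite{BKN12, LW17, BLS19, PS22}, but much less is known about them in general. By the theory of Cheeger, Fukaya and Gromov \cite{CFG92}, each sufficiently collapsed metric $\bar g(t)$ is {\it close} to a metric with local nilpotent symmetries. The question is whether the solution itself is symmetric.

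Krishnan, Pediconi and Sbiti \cite{KPS} studied this question for compact homogeneous solutions, which are always of Type I \cite{BLS19}. They proved invariance under the collapsing torus under two hypotheses: the solution is diagonal with respect to a special decomposition of the isotropy representation, and the collapsing torus does not depend on the sequence of times. Krishnan and Pediconi \cite{KP26} then showed that every compact homogeneous ancient solution has a shrinking soliton among its blow-down limits. Our main result produces toral symmetries without homogeneity or compactness.

\begin{thmint} \label{thm:A}
Every collapsed Type I ancient solution to the Ricci flow is, after passing to a finite cover, invariant under an effective action of a torus of positive dimension.
\end{thmint}

Neither the finite cover nor the Type I bound can be omitted (see Section \ref{sect:examples}). In the simply connected case we can say more. The isometry group $\I$ of $g(t)$ does not depend on $t$ \cite{CZ06, Kot10}. We call the maximal torus $\T$ of the center of its identity component $\I_0$ the {\it central torus} of the solution. On a homogeneous space $\mathsf{G}/\mathsf{H}$ with $\mathsf{G}$ connected, $\T$ commutes with $\mathsf{G}$. It therefore acts by right translations, like the tori of \cite{KPS}.

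\begin{thmint} \label{thm:B}
There exists $\kappa = \kappa(n,\Lambda)>0$ with the following property. If a Type I ancient solution on a simply connected manifold is not $\kappa$-non-collapsed, then its central torus is non-trivial and has no fixed point.
\end{thmint}

For instance, every Type I ancient solution on $\R^n$ is $\kappa(n,\Lambda)$-non-collapsed (see Corollary \ref{cor:noncollapsed}). Theorem \ref{thm:B} also applies to positive Einstein metrics and to shrinking solitons with bounded curvature. For simply connected shrinking solitons with bounded curvature and finite second homotopy group, a uniform non-collapsing theorem was obtained by Dong and Li \cite{DL24}. \smallskip

Next, we show that $\T$ accounts for all the collapsing directions at most times. As in \cite{CFG92}, these directions are detected by short loops in the orthonormal frame bundle. The {\it upper logarithmic density} of a set $\mathcal{B} \subset (-\infty,-1]$ is $\limsup_{\tau \to \infty} \frac1{\log \tau}\int_{\mathcal{B} \cap [-\tau,-1]} \frac{dt}{|t|}$.

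\begin{thmint} \label{thm:C}
Let $g(t)$ be a Type I ancient solution on a simply connected manifold $M$, let $p \in M$ and let $\delta>0$. There is a set of times $\mathcal{B}$ of upper logarithmic density at most $\delta$ such that the following holds for every $R>0$, with some $\varepsilon = \varepsilon(n,\Lambda,\delta,R) \in (0,\frac12)$.

Let $t \notin \mathcal{B}$, let $u$ be a $\bar g(t)$-orthonormal frame over $B_{\bar g(t)}(p,R)$, and let $c$ be a path of length $\ell \leq \varepsilon$ in the frame bundle of $\bar g(t)$ from $u$ to $\phi u$, where $\phi \in \I$. Then $\phi = \exp X$ for a Killing field $X$ whose orbit $s \mapsto \exp(sX)u$, $s \in [0,1]$, has length at most $2\ell$. This orbit is homotopic to $c$, with fixed endpoints, through paths of length at most $4\ell$ that sweep out area at most $32\ell^2$. If $c$ is a loop, then $X \in {\rm Lie}(\T)$.
\end{thmint}

Theorem \ref{thm:C} is the core of the paper. In the symmetry improvement arguments of \cite{Bre20, Lai22}, one follows a given approximate symmetry from $t = -\infty$ and shows that it gets better. This is not available to us because, as pointed out in \cite{KPS}, the collapsing directions might keep changing. Instead, we measure all approximate symmetries at once. Using the Killing transport of Kostant and Nomizu \cite{Kos55, Nom60}, we define an {\it asymmetry seminorm} on each tangent space of the frame bundle, whose kernel consists of the Killing fields. When $|t|$ is divided by a fixed factor, the determinant of this seminorm, taken modulo the kernel, grows by at most a bounded factor. If there is a short loop that does not come from a Killing field, it drops by a very large factor, {\it whatever the direction of the loop}. Since the determinant is bounded above, and is positive at $t=-1$, such drops are rare. This last step is similar to the choice of good scales by Gram determinants in \cite{Kle10}. \smallskip

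Finally, we use Theorem \ref{thm:C} to prove an analogue of the Cheeger--Gromoll structure theorem \cite{CG71}, with no sign assumption on the Ricci curvature.

\begin{thmint} \label{thm:D}
The universal cover of a Type I ancient solution $(M,g(t))$ is a product $(M',g'(t)) \times \R^k$, where $\R^k$ is flat and $g'(t)$ has compact isometry group. The group $\pi_1(M)$ is finitely generated and has an abelian subgroup of index at most $C(n,\Lambda)$. If $M$ is compact, then so is $M'$.
\end{thmint}

For non-collapsed ancient solutions, the fundamental group is known to be finite \cite{Yok09, Bam21}. Two questions are left open here: whether the set $\mathcal{B}$ can be taken to be bounded, and whether every collapsed Type I ancient solution has a soliton as a blow-down limit. \medskip

The paper is structured in the following way. Section \ref{sect:prel} fixes the notation and sets up the calculus on the frame bundle. In Section \ref{sect:seminorm}, we introduce the asymmetry seminorm and estimate it along the flow. Theorems \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sect:symmetries}, and Theorems \ref{thm:A} and \ref{thm:D} in Section \ref{sect:splitting}. Section \ref{sect:examples} contains applications and examples. Appendix \ref{sect:appendix} supplies the proofs of three standard estimates.

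\section{Preliminaries} \label{sect:prel}

\subsection{Type I ancient solutions} \hfill \par

Let $g(t)$ satisfy \eqref{eq:typeI}. We denote by $d_t$ and $B_t$ its distance and its balls. The letter $C$ denotes positive constants that depend only on $n$ and $\Lambda$, unless a further dependence is displayed. For $\tau \geq 1$, the solution $\tau^{-1}g(\tau t)$ satisfies \eqref{eq:typeI} with the same $\Lambda$. By Shi's estimates \cite{Shi89}, $|\nabla^k \Rm(\bar g(t))| \leq C(k)$. Hence the pull-back of $\bar g(t)$ to a tangent ball of uniform radius is uniformly controlled, with all its derivatives. Local estimates are always carried out on such balls, so they do not involve the injectivity radius.

If a unit speed $g(t)$-geodesic $\gamma$ is shortest among the nearby paths with the same endpoints, then the second variation formula gives
\begin{equation} \label{eq:secondvar}
\int_\gamma \Ric(\gamma',\gamma') \leq \frac{C_0}{2\sqrt{|t|}} \, , \qquad C_0 = C_0(n,\Lambda)
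\end{equation}
(see \cite[Section 17]{Ham95} and \cite[Lemma 8.3]{Per02}). In particular,
\begin{equation} \label{eq:distortion}
d_t \leq d_{t'} + C_0\sqrt{|t|} \quad \text{for } t \leq t' \leq -1 \, .
\end{equation}

Given $p \in M$, let $\nu_t$ be the conjugate heat kernel measures based at $(p,-1)$. They are probability measures, with positive density for $t<-1$, and $\nu_{-1} = \delta_p$. If $f$ and $(\partial_t - \Delta)f$ grow at most exponentially in space, then
\begin{equation} \label{eq:conj}
\frac{d}{dt}\int f \, d\nu_t = \int (\partial_t - \Delta) f \, d\nu_t \, .
\end{equation}
The following facts are proved in Appendix \ref{sect:appendix}.

\begin{lemma} \label{lem:standard}
Let $p \in M$.
\begin{itemize}
\item[i)] For all $a>0$ and $t \leq -1$, we have $\int \exp\big(a\, d_t(p,\cdot)/\sqrt{|t|}\big)\, d\nu_t \leq C(a)$.
\item[ii)] Let $f \geq 0$ grow at most exponentially and satisfy $(\partial_t - \Delta)f \leq \frac{a}{|t|}f$, with $a \geq 0$. Then, for $t \leq -2$ and $s \in [4t,2t]$, we have $f(\cdot,t) \leq C(a,R)\int f \, d\nu_s$ on $B_t(p,R\sqrt{|t|})$.
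\item[iii)] If the unit ball of $\bar g(t_i)$ at $p$ has volume at least $v>0$ along a sequence $t_i \to -\infty$, then the solution is $\kappa(n,\Lambda,v)$-non-collapsed.
\end{itemize}
\end{lemma}

\subsection{The frame bundle and Killing fields} \label{subsect:frames} \hfill \par

Let $\pi: P \to M$ be the orthonormal frame bundle of $\bar g(t)$. For $v \in \R^n$, let $H_v$ be the horizontal vector field with $d\pi(H_v(u)) = uv$, and set $H_i \coloneqq H_{e_i}$. Let $V_a$ be the vertical fields generated by an orthonormal basis of $\mathfrak{so}(n)$. The $H_i$ and the $V_a$ form a global frame $Y_1, \dots, Y_N$ of $P$, where $N = n(n+1)/2$. We denote by $\gP$ the metric for which this frame is orthonormal, and by $|\cdot|$ its norm. For $y \in \R^N$ we set $Y_y \coloneqq \sum y^\alpha Y_\alpha$. The flow of a vector field $Y$ is written $\Fl^Y_s$.

Tensors on $M$ are regarded as $\On$-equivariant, vector-valued functions on $P$, so that $H_i$ acts as the covariant derivative. We set
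$$
\Psi \coloneqq (\Rm, \nabla \Rm) : P \to (\R^n)^{\otimes 4} \oplus (\R^n)^{\otimes 5} \, .
$$
The brackets $[V_a,Y_\alpha]$ have constant coefficients, while $[H_i,H_j]$ is vertical, with coefficients linear in $\Rm$. Thus the structure functions of the frame are bounded, with all their derivatives. It follows that $(P,\gP)$ is complete with bounded curvature. By volume comparison, an $\varepsilon$-separated subset of $\pi^{-1}(B_{\bar g(t)}(p,R))$ has at most $C(\varepsilon,R)$ elements.

A {\it word} is a composition $w = \Fl_1^{H_{v_m}} \circ \dots \circ \Fl_1^{H_{v_1}}$, and its length is $|w| \coloneqq \sum |v_j|$. It moves every frame by parallel transport along a broken geodesic. Since the Lie derivatives $\Lie_{H_i}\gP$ are bounded,
\begin{equation} \label{eq:dw}
|dw(\xi)| \leq e^{C|w|}|\xi| \quad \text{for all } \xi \in TP \, .
\end{equation}

The group $\I$ acts freely on $P$ and preserves $\Psi$ and all the $Y_\alpha$. Hence a Killing field $X$ lifts to a field $\hat X$ that commutes with the $Y_\alpha$ and satisfies $d\Psi(\hat X)=0$. Its norm is given by $|\hat X|^2 = |X|^2 + |\nabla X|^2$, computed with $\bar g(t)$. We denote by $\K \subset TP$ the subbundle spanned by these lifts.

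The sections of the bundle $E \coloneqq TP/\On$ over $M$ are the $\On$-invariant vector fields on $P$. The formula $D_{uv}\xi \coloneqq [H_v,\xi](u)$ defines the {\it Killing connection} on $E$ \cite{Kos55}. Its parallel transport along a broken geodesic is the differential of the corresponding word. Its parallel sections are exactly the lifts of Killing fields, because the flow of an invariant field commuting with all the $H_v$ covers a flow on $M$ that maps orthonormal frames to orthonormal frames. If $[H_i,H_j] = \sum_a c_{ij}^a V_a$, then the curvature of $D$ is $F_{ij}\xi = [[H_i,H_j],\xi] = -\sum_a dc_{ij}^a(\xi)V_a$. In particular,
\begin{equation} \label{eq:curvD}
|F_{ij}\xi| \leq C\,|d\Psi(\xi)| \, .
\end{equation}

We will use coordinates in which the orbits of Killing fields through the origin are straight lines.

\begin{lemma} \label{lem:chart}
There is $r_0 = r_0(n,\Lambda) \in (0,1)$, with $2r_0$ less than the conjugate radius of $P$, such that for every $u \in P$ there is a local diffeomorphism $\Phi_u : \{\xi \in T_uP : |\xi|<r_0\} \to P$ with $\Phi_u(0)=u$ and the following properties.
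\begin{itemize}
\item[i)] The differential of $\Phi_u$ distorts lengths by a factor of at most $2$.
\item[ii)] If $X$ is a Killing field with $|\hat X_u|<r_0$, then $\Phi_u(\hat X_u) = \exp(X)u$.
\item[iii)] If $|\xi|<r_0$ and $s \in [0,1]$, then $\frac{d}{ds}\Phi_u(s\xi) = d\Fl_1^{Y_y}(\xi)$ for some $y \in \R^N$ with $|y| \leq 2|\xi|$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $T_uP$ with $\R^N$ by means of the frame, and set $e(y) \coloneqq \Fl_1^{Y_y}(u)$. By the bounds on the structure functions, $e$ is a local diffeomorphism on a ball of uniform radius. On this ball, the vector fields
$$
X_\xi(y) \coloneqq (de_y)^{-1}\big(d\Fl_1^{Y_y}(\xi)\big) \, , \qquad \xi \in T_uP \, ,
$$
depend linearly on $\xi$, have uniformly smooth coefficients, and satisfy $X_\xi(0) = \xi$. Hence $\psi(\xi) \coloneqq \Fl_1^{X_\xi}(0)$ is uniformly smooth near $0$, and $d\psi_0$ is the identity. Set $\Phi_u \coloneqq e \circ \psi$. For $r_0$ small, i) holds and $|\psi(\xi)| \leq 2|\xi|$. Since $\psi(s\xi) = \Fl_s^{X_\xi}(0)$, iii) holds with $y = \psi(s\xi)$. Finally, if $\xi = \hat X_u$, then $X_\xi = e^*\hat X$ because $\hat X$ commutes with $Y_y$. This gives ii).
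\end{proof}

\subsection{The heat operator on the frame bundle} \label{subsect:heat} \hfill \par

Consider now the unnormalized metrics $g(t)$ on an interval $[t_0,-1]$, where $t_0$ will depend only on $n$. The constructions above apply to them as well. We identify their frame bundles with a single bundle $P$ by evolving frames according to $\partial_t u = \Ric \circ u$, as in \cite{Ham93}. Then the fields $V_a$ and the lifts of the Killing fields do not depend on time. On the other hand, $\partial_t H_i - \sum_j \Ric_{ij}H_j$ is vertical, with coefficients linear in $\nabla \Rm$.

We write $\Lie_i \coloneqq \Lie_{H_i}$ and let
$$
\Box \coloneqq \partial_t - \sum_i \Lie_i\Lie_i
$$
act on tensor fields on $P$. This operator commutes with $d$. On functions pulled back from $M$ it is $\partial_t - \Delta$. On $\On$-invariant symmetric $2$-tensors, that is, on sections of $S^2E^*$, it is the heat operator of the connection $D$. The usual evolution equations read
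\begin{equation} \label{eq:evolRm}
\Box \nabla^k \Rm = \sum_{j=0}^k \nabla^j \Rm * \nabla^{k-j}\Rm \, ,
\end{equation}
where $*$ denotes bilinear maps with constant coefficients. The tensors $\Lie_i\gP$, $\Lie_i\Lie_i\gP$ and $\partial_t\gP$ are bounded by $C$. Inequalities between symmetric $2$-tensors are meant in the sense of quadratic forms.

\begin{lemma} \label{lem:maxprinciple}
Let $S(t)$ be a bounded, smooth family of symmetric $2$-tensors on $P$, not necessarily $\On$-invariant. If $\Box S \leq 0$ and $S(t_0) \leq 0$, then $S \leq 0$ on $[t_0,-1]$.
\end{lemma}

\begin{proof}
Since the curvature is bounded, there is a proper smooth function $\rho \geq 1$ on $M$ with bounded gradient and Hessian. For $a$ large, $S' \coloneqq e^{at}\rho\,\gP$ satisfies $\Box S' >0$. If $S - \epsilon S'$ does not remain negative definite for some $\epsilon>0$, there is a first time at which it has a null vector $\xi \neq 0$. Evaluating it on $d\Fl_s^{H_i}(\xi)$ gives a function of $s$ with a maximum at $s=0$. Hence $\Box(S-\epsilon S')(\xi,\xi) \geq 0$, which is a contradiction.
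\end{proof}

\section{The asymmetry seminorm} \label{sect:seminorm}

From now until the end of Subsection \ref{subsect:parallel}, $M$ is simply connected.

\subsection{Definition and smoothing} \hfill \par

Let $P$ be the frame bundle of $\bar g(t)$. Let $A \geq A_0$ be a parameter, where $A_0 = A_0(n,\Lambda)$ is large. Until $A$ is fixed in Proposition \ref{prop:q}, {\it the constants $C$ do not depend on $A$}.

\begin{definition}
The {\it asymmetry seminorm} of $\bar g(t)$ is given by
$$
\|\xi\| \coloneqq \sup_w \, e^{-A|w|}\,\big|d(\Psi \circ w)(\xi)\big| \, , \qquad \xi \in TP \, ,
$$
where the supremum is taken over all words.
\end{definition}

This seminorm is $\On$-invariant. By its definition and by \eqref{eq:dw},
\begin{equation} \label{eq:seminorm}
|d\Psi(\xi)| \leq \|\xi\| \leq C|\xi| \, , \qquad e^{-A|w|}\|\xi\| \leq \|dw(\xi)\| \leq e^{A|w|}\|\xi\| \, .
\end{equation}

\begin{lemma} \label{lem:kernel}
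We have $\|\xi\| = 0$ if and only if $\xi \in \K$.
\end{lemma}

\begin{proof}
The functions $\Psi \circ w$ are invariant under isometries, so the seminorm vanishes on $\K$. Conversely, its kernel defines a $D$-parallel subbundle of $E$ by \eqref{eq:seminorm}, and this subbundle is flat by \eqref{eq:curvD}. Since $M$ is simply connected, it is spanned by parallel sections.
\end{proof}

Let $\hat q$ be the inner product on $TP/\K$ whose unit ball is the John ellipsoid of $\|\cdot\|$. Then
$$
\|\xi\|^2 \leq \hat q(\xi,\xi) \leq N\|\xi\|^2 \, .
$$
The form $\hat q$ is $\On$-invariant. It is Borel measurable in space and time, because the seminorm is lower semicontinuous and the John ellipsoid depends continuously on the norm. For an inner product $q$ on $T_uP/\K$, we denote by $\det q$ its determinant relative to the quotient metric induced by $\gP$. We define
$$
\lambda(x,t) \coloneqq \log\det \hat q_u \, , \qquad u \in \pi^{-1}(x) \, ,
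$$
with $\lambda \coloneqq 0$ if $\K = TP$. By Lemma \ref{lem:kernel}, $\lambda$ is finite. Words preserve $\K$, so \eqref{eq:dw} and \eqref{eq:seminorm} give
\begin{equation} \label{eq:lambda}
\lambda \leq C \, , \qquad |\lambda(x,t) - \lambda(y,t)| \leq C + CA\, d_{\bar g(t)}(x,y) \, .
\end{equation}

We need a smooth substitute for $\hat q$. It is essential that the constant $c_n$ below depends only on $n$.

\begin{lemma} \label{lem:smoothing}
There is a smooth, $\On$-invariant symmetric $2$-tensor $q_0$ on $P$, with bounded derivatives of all orders, such that
$$
e^{-2}\|\xi\|^2 \leq q_0(\xi,\xi) \leq Ne^2\|\xi\|^2 \, , \qquad \pm\Lie_{H_v}q_0 \leq c_nA|v|\,q_0 \, ,
$$
where $c_n \geq 1$ depends only on $n$.
\end{lemma}

\begin{proof}
Fix a smooth function $\varphi \geq 0$ supported in $[0,1)$, constant near $0$, with $\int_{\R^n}\varphi(|v|)\,dv = 1$. Set
$$
q_0 \coloneqq \int_{\R^n} A^n\varphi(A|v|)\,\big(\Fl_1^{H_v}\big)^*\hat q \; dv \, .
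$$
This tensor is invariant, and the first pair of inequalities follows from \eqref{eq:seminorm}.

To differentiate $q_0$, we view it as a section of $S^2E^*$ and pull everything back to a tangent ball. If $A_0$ is large, then for $z$ near the origin
$$
q_0(z) = \int \theta(z,y)\,\Pi_{zy}^*\,\hat q(y)\, dy \, , \qquad \theta(z,y) \coloneqq A^n\varphi\big(A\,d(z,y)\big)\,{\rm Jac}(\exp_z^{-1})(y) \, .
$$
Here $\Pi_{zy}$ is the $D$-parallel transport along the short geodesic $\gamma:[0,1] \to M$ from $z$ to $y$. Both $\theta$ and $\Pi$ are smooth, with bounded derivatives, so the same holds for $q_0$. Moreover, $\int |\nabla_z\theta|\,dy \leq c_n'A + C$, where $c_n'$ depends only on $n$.

Now move $z$ with unit speed, keeping $y$ fixed and $\xi \in E_z$ parallel. Then the derivative of $\Pi_{zy}\xi$ is, up to sign,
$$
\int_0^1 \Pi_{\gamma(s)y}\, F\big(\gamma'(s),J(s)\big)\, \Pi_{z\gamma(s)}\xi \; ds \, ,
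$$
where $J$ is a Jacobi field with $|J| \leq 2$, and $|\gamma'| \leq 1/A$. By \eqref{eq:curvD} and \eqref{eq:seminorm}, we have $\|F_{ij}\eta\| \leq C\|\eta\|$ for all $\eta$. Hence this derivative has seminorm at most $C\|\xi\|$. Altogether,
$$
|(D_vq_0)(\xi,\xi)| \leq (Ne^2c_n'A + C)\,|v|\,\|\xi\|^2 \, ,
$$
and the claim follows for $A_0$ large.
\end{proof}

\subsection{Evolution along the Ricci flow} \label{subsect:evolution} \hfill \par

Set $L \coloneqq 2c_n$ and $t_0 \coloneqq -L^2$. We work on $[t_0,-1]$, in the setting of Subsection \ref{subsect:heat}. Apply Lemma \ref{lem:smoothing} to $\bar g(t_0) = L^{-2}g(t_0)$, and transfer $q_0$ to the frame bundle of $g(t_0)$ by rescaling the frames. This divides the fields $H_v$ by $L$, and it changes $\gP$ and the two components of $\Psi$ by bounded factors. Therefore, in terms of $g(t_0)$,
\begin{equation} \label{eq:initial}
C^{-1}|d\Psi(\xi)|^2 \leq q_0(\xi,\xi) \leq C|\xi|^2 \, , \qquad \pm\Lie_{H_v}q_0 \leq \tfrac12 A|v|\,q_0 \, .
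\end{equation}
Let $q(t)$ be the bounded solution of
$$
\Box q = 0 \, , \qquad q(t_0) = q_0 \, .
$$
This is a linear, strictly parabolic system for a section of $S^2E^*$, whose coefficients are bounded with all their derivatives. Hence $q$ exists and has bounded derivatives. The next proposition shows that the flow increases the constant $A/2$ in \eqref{eq:initial} only by an {\it additive} amount, so that the gain from the rescaling is not lost.

\begin{proposition} \label{prop:q}
One can choose $A = A(n,\Lambda)$ such that the following hold on $[t_0,-1]$:
\begin{itemize}
\item[i)] $|d\Psi(\xi)|^2 + (t-t_0)\sum_i|d(H_i\Psi)(\xi)|^2 \leq C\,q(\xi,\xi)$;
\item[ii)] $\pm\Lie_{H_v}q \leq A|v|\,q$;
\item[iii)] the kernel of $q$ is $\K$.
\end{itemize}
\end{proposition}

\begin{proof}
Comparing $q$ with $0$ and with $Ce^{C(t-t_0)}\gP$ by means of Lemma \ref{lem:maxprinciple}, we get $0 \leq q \leq C\gP$. \smallskip

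\noindent{\it Proof of i).} Let $k(\xi,\xi) \coloneqq |d\Psi(\xi)|^2$ and $k_1(\xi,\xi) \coloneqq \sum_i|d(H_i\Psi)(\xi)|^2$. By \eqref{eq:evolRm}, $\Box\Psi$ is a polynomial in $\Psi$, and $\Box H_i\Psi$ is a polynomial in $\Psi$ and the $H_j\Psi$. Since $\Box$ commutes with $d$, we obtain
$$
\Box k \leq Ck - 2k_1 \, , \qquad \Box k_1 \leq C(k+k_1) \, .
$$
Thus $k_* \coloneqq k + (t-t_0)k_1$ satisfies $\Box k_* \leq Ck_*$. By \eqref{eq:initial}, Lemma \ref{lem:maxprinciple} applies to $e^{-C(t-t_0)}k_* - Cq$, and i) follows. \smallskip

\noindent{\it Proof of ii).} By invariance, it is enough to prove that $\Lie_1q \leq Aq$. Let $W_j \coloneqq [H_j,H_1]$. Commuting Lie derivatives gives
\begin{equation} \label{eq:commutator}
\Box\Lie_1 - \Lie_1\Box = \Lie_U - 2\sum_j \Lie_j\Lie_{W_j} \, , \qquad U \coloneqq \partial_tH_1 + \sum_j[H_j,W_j] \, .
\end{equation}
The fields $W_j$ are vertical. The field $U$ is vertical too, because the horizontal parts of its two summands are $\sum_j\Ric_{1j}H_j$ and $-\sum_j\Ric_{1j}H_j$. This is the familiar cancellation in the Bochner formula along the Ricci flow. The coefficients $U^a$ and $W_j^a$, and the functions $H_jW_j^a$, are linear in $\Psi$.

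For a vertical field $W = \sum_a W^aV_a$, the invariance of $q$ gives
\begin{align*}
(\Lie_Wq)(\xi,\xi) &= 2\sum_a dW^a(\xi)\,q(V_a,\xi) \, , \\
(\Lie_j\Lie_Wq)(\xi,\xi) &= 2\sum_a d(H_jW^a)(\xi)\,q(V_a,\xi) + 2\sum_a dW^a(\xi)\Big((\Lie_jq)(V_a,\xi) + q([H_j,V_a],\xi)\Big) \, .
\end{align*}
Write $q\xi$ for the covector $q(\xi,\cdot)$, and define two symmetric $2$-tensors by
$$
\beta(\xi,\xi) \coloneqq |q\xi|^2 \, , \qquad \beta_1(\xi,\xi) \coloneqq \sum_j|(\Lie_jq)\xi|^2 \, .
$$
By \eqref{eq:commutator} and the two formulas above,
$$
(\Box\Lie_1q)(\xi,\xi) \leq C\,|d\Psi(\xi)|\Big(|q\xi| + \sum_j|(\Lie_jq)\xi|\Big) \, , \quad \text{so that} \quad \Box\Lie_1q \leq \beta_1 + C\beta + Ck \, .
$$
On the other hand, since $\Box q=0$, the product rule gives
$$
(\Box\beta)(\xi,\xi) = -2\beta_1(\xi,\xi) - 4\sum_j(\Lie_j\gP^{-1})\big((\Lie_jq)\xi,q\xi\big) + (\Box\gP^{-1})(q\xi,q\xi) \, ,
$$
and hence $\Box\beta \leq -\beta_1 + C\beta$. We have $\beta \leq Cq$ because $0 \leq q \leq C\gP$, and $k \leq Cq$ by i). Thus there is a constant $C_1$, independent of $A$, such that
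$$
\Box(\Lie_1q + \beta) \leq C_1q \quad \text{on } [t_0,-1] \, , \qquad \Lie_1q + \beta \leq \big(\tfrac12A + C_1\big)q \quad \text{at } t=t_0 \, .
$$
We apply Lemma \ref{lem:maxprinciple} to $\Lie_1q + \beta - \big(\frac12A + C_1 + C_1(t-t_0)\big)q$ and obtain $\Lie_1q \leq (\frac12A + C_1L^2)q$. It remains to set $A \coloneqq \max\{A_0,2C_1L^2\}$. \smallskip

\noindent{\it Proof of iii).} Let $X$ be a Killing field. Then $q(\hat X,\hat X)$ is a function on $M$ that solves the heat equation and vanishes at $t_0$. It grows at most exponentially by \eqref{eq:dw}, so it vanishes identically. Conversely, if $q(\xi,\xi)=0$, then i) and ii) give $d(\Psi \circ w)(\xi)=0$ for every word $w$. Hence $\xi \in \K$ by Lemma \ref{lem:kernel}.
\end{proof}

From now on $A$ is fixed as above, and we absorb it into the constants $C$. We write $|\xi|_q \coloneqq q(\xi,\xi)^{1/2}$. At time $-1$ we have $\bar g = g$, and Proposition \ref{prop:q} yields
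\begin{equation} \label{eq:qbounds}
|d\Psi(\xi)| + |d(Y_\alpha\Psi)(\xi)| \leq C|\xi|_q \, , \qquad \big|d\Fl_1^{Y_y}(\xi)\big|_q \leq e^{A|y|/2}|\xi|_q \, .
\end{equation}
Here we used that $V_a\Psi$ is linear in $\Psi$ and that $\Lie_{V_a}q=0$. In particular, every word satisfies
\begin{equation} \label{eq:longwords}
e^{-A|w|}\,|d(\Psi \circ w)(\xi)| \leq Ce^{-A|w|/2}|\xi|_q \, , \qquad \text{and so} \quad \|\xi\| \leq C|\xi|_q \, .
\end{equation}

\begin{proposition} \label{prop:det}
Let $u \in \pi^{-1}(x)$ and $\xi \in T_uP \setminus \K$. Then
$$
\lambda(x,-1) \leq \lambda(x,-L^2) + C + 2\log\frac{\|\xi\|}{|\xi|_q} \, ,
$$
where both $\|\xi\|$ and $|\xi|_q$ are taken at time $-1$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:q}, $q$ is an inner product on $TP/\K$, and $\mu \coloneqq \log\det q$ is a smooth function on $M \times [t_0,-1]$. The bundle $\K$ is time-independent and is preserved by the flows of the $H_i$. Therefore $\partial_t$ and $\Lie_i$ act on the tensors of $TP/\K$. Let $h$ be the quotient metric induced by $\gP$. Its inverse is the restriction of $\gP^{-1}$ to the annihilator of $\K$, so $\Lie_ih$ and $\Box h$ are bounded relative to $h$. Differentiating the determinant, we find
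\begin{align*}
H_i\mu &= {\rm tr}(q^{-1}\Lie_iq) - {\rm tr}(h^{-1}\Lie_ih) \, , \\
(\partial_t-\Delta)\mu &= \sum_i{\rm tr}\big((q^{-1}\Lie_iq)^2\big) - {\rm tr}(h^{-1}\Box h) - \sum_i{\rm tr}\big((h^{-1}\Lie_ih)^2\big) \, .
\end{align*}
Both expressions are bounded by $C$, by Proposition \ref{prop:q} ii). Using \eqref{eq:conj} and Lemma \ref{lem:standard} i) with base point $x$, we get
$$
\mu(x,-1) \leq \int\mu(\cdot,t_0)\,d\nu_{t_0} + C \leq \mu(x,t_0) + C \leq \lambda(x,t_0) + C \, .
$$
The last inequality comes from Lemma \ref{lem:smoothing}. Finally, $\lambda(x,-1) - \mu(x,-1)$ is the sum of the logarithms of the eigenvalues of $\hat q$ relative to $q$. All of these eigenvalues are at most $C$ by \eqref{eq:longwords}, and the smallest one is at most $N\|\xi\|^2/|\xi|_q^2$.
\end{proof}

\section{Existence of toral symmetries} \label{sect:symmetries}

\subsection{The effect of a short loop} \hfill \par

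The derivative of a function along a loop has mean zero. We use this to show that $\|\xi\|$ is much smaller than $|\xi|_q$ when $\xi$ points along a short loop. As $|\xi|_q$ may already be far smaller than the length of the loop, all errors must be measured by $|\xi|_q$. This is the purpose of the next lemma, in which we keep the notation of Subsection \ref{subsect:evolution} and work at time $-1$.

\begin{lemma} \label{lem:secondderiv}
If $|w| \leq R$, then $f \coloneqq \Psi \circ w$ satisfies $|d(Y_\alpha f)(\xi)| \leq C(R)\,|\xi|_q$ for all $\alpha$ and all $\xi \in TP$.
\end{lemma}

\begin{proof}
Let $w_s$, for $0 \leq s \leq |w|$, be the initial part of $w$ of length $s$. It is the flow of $H_{v(s)}$, for a piecewise constant unit vector $v(s)$. Write $[H_v,Y_\beta] = \sum_\gamma c_{v\beta}^\gamma Y_\gamma$ and
$$
dw_s(Y_\alpha(u)) = \sum_\beta a^\beta(s,u)\,Y_\beta(w_su) \, .
$$
The coefficients solve the linear system
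$$
\partial_sa^\gamma(s,u) = -\sum_\beta c_{v(s)\beta}^\gamma(w_su)\,a^\beta(s,u) \, , \qquad a^\gamma(0,u) = \delta_\alpha^\gamma \, ,
$$
so $|a^\gamma| \leq C(R)$. The structure functions are affine in $\Psi$, and hence $|d(c_{v\beta}^\gamma \circ w_s)(\xi)| \leq C(R)|\xi|_q$ by \eqref{eq:qbounds}. Differentiating the system in the direction $\xi$ and applying Gronwall's inequality, we get $|da^\gamma(\xi)| \leq C(R)|\xi|_q$. The lemma now follows from \eqref{eq:qbounds} and the identity $Y_\alpha f = \sum_\beta a^\beta(|w|,\cdot)\,(Y_\beta\Psi) \circ w$.
\end{proof}

We can now prove our main estimate.

\begin{theorem} \label{thm:mainestimate}
There is $C_2 = C_2(n,\Lambda)>0$ such that
\begin{equation} \label{eq:growth}
\lambda(x,t) \leq \lambda(x,L^2t) + C_2 \quad \text{for all } x \in M \text{ and } t \leq -1 \, .
\end{equation}
Moreover, for every $b>0$ there is $\varepsilon_1 = \varepsilon_1(n,\Lambda,b) \in (0,r_0)$ with the following property. Let $u$ be a $\bar g(t)$-orthonormal frame at $x$. If there is $\xi \in T_uP \setminus \K$ with $|\xi| \leq \varepsilon_1$ and $\Phi_u(\xi) \in \I \cdot u$, then
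\begin{equation} \label{eq:drop}
\lambda(x,t) \leq \lambda(x,L^2t) - b \, .
\end{equation}
\end{theorem}

\begin{proof}
If $\K = TP$, there is nothing to prove. By rescaling, we may assume that $t=-1$. Then \eqref{eq:growth} follows from Proposition \ref{prop:det} and \eqref{eq:longwords}.

Let $\xi$ be as in the statement, let $|w| \leq R$, and set $f \coloneqq \Psi \circ w$. For $|y| \leq 2\varepsilon_1$, Lemma \ref{lem:secondderiv} and \eqref{eq:qbounds} give
$$
\Big|df\big(d\Fl_1^{Y_y}(\xi)\big) - df(\xi)\Big| = \bigg|\int_0^1 d(Y_yf)\big(d\Fl_s^{Y_y}(\xi)\big)\,ds\bigg| \leq C(R)\,\varepsilon_1|\xi|_q \, .
$$
By Lemma \ref{lem:chart} iii), this means that
$$
\Big|\frac{d}{ds}f(\Phi_u(s\xi)) - df(\xi)\Big| \leq C(R)\,\varepsilon_1|\xi|_q \quad \text{for all } s \in [0,1] \, .
$$
Since $f$ is invariant under isometries, $f(\Phi_u(\xi)) = f(u)$. Integrating in $s$, we obtain $|df(\xi)| \leq C(R)\,\varepsilon_1|\xi|_q$. For the words of length greater than $R$ we use \eqref{eq:longwords}. Therefore
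$$
\|\xi\| \leq \big(C(R)\,\varepsilon_1 + Ce^{-AR/2}\big)|\xi|_q \, .
$$
Choosing first $R$ large and then $\varepsilon_1$ small, we deduce \eqref{eq:drop} from Proposition \ref{prop:det}.
\end{proof}

\subsection{Short loops are orbits of the central torus} \hfill \par

We write $\mathfrak{t} \coloneqq {\rm Lie}(\T)$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \eqref{eq:growth}, the function $\sigma(t) \coloneqq C_2 + \lambda(p,L^2t) - \lambda(p,t)$ is non-negative. We set
$$
\mathcal{B} \coloneqq \{t \leq -1 : \sigma(t) > C_2/\delta\} \, .
$$
For every $t \in [-L^2,-1]$, the upper bound in \eqref{eq:lambda} gives
$$
\sum_{j=0}^{m-1}\sigma(L^{2j}t) = mC_2 + \lambda(p,L^{2m}t) - \lambda(p,t) \leq mC_2 + C - \lambda(p,t) \, .
$$
Since $\lambda(p,t)$ is finite, it follows that
$$
\limsup_{m \to \infty}\frac1m\,\#\{0 \leq j<m : L^{2j}t \in \mathcal{B}\} \leq \delta \, .
$$
We integrate over $[-L^2,-1]$ against $dt/|t|$ and use the reverse Fatou lemma. This shows that $\mathcal{B}$ has upper logarithmic density at most $\delta$.

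Now let $t \notin \mathcal{B}$ and $x \in B_{\bar g(t)}(p,R)$. By \eqref{eq:distortion}, $x \in B_{\bar g(L^2t)}(p,R+C_0)$. Hence \eqref{eq:lambda} gives
$$
\lambda(x,L^2t) - \lambda(x,t) < b \coloneqq C_2/\delta + C(1+R) \, .
$$
Set $\varepsilon \coloneqq \frac12\varepsilon_1(n,\Lambda,b)$, and let $c$ be a path of length $\ell \leq \varepsilon$ from $u \in \pi^{-1}(x)$ to $\phi u$. By Lemma \ref{lem:chart} i), $c$ lifts through $\Phi_u$ to a path $\tilde c$ of length at most $2\ell$ starting at $0$. Its endpoint $\xi$ satisfies $|\xi| \leq 2\ell \leq \varepsilon_1$ and $\Phi_u(\xi) = \phi u$. Since \eqref{eq:drop} fails, we must have $\xi \in \K$. Thus $\xi = \hat X_u$ for a Killing field $X$, and $\Phi_u(s\xi) = \exp(sX)u$ for $s \in [0,1]$. This orbit has length $|\xi| \leq 2\ell$, and $\phi = \exp X$ because $\I$ acts freely on $P$.

The linear homotopy from $\tilde c$ to the segment $s \mapsto s\xi$ consists of paths of length at most $2\ell$, and it has area at most $8\ell^2$. Its image under $\Phi_u$ is the required homotopy.

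Finally, suppose that $c$ is a loop, so that $\exp X$ is the identity. For $a \in \I_0$ close to the identity, the field $X' \coloneqq {\rm Ad}(a)X$ also exponentiates to the identity. Hence $\Phi_u(\hat X'_u) = u = \Phi_u(\hat X_u)$. As $\Phi_u$ is locally injective, $X'=X$. So $\exp(\R X)$ is a compact, connected, central subgroup of $\I_0$, which means that $X \in \mathfrak{t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $\T$ fixes a point $p$. This includes the case in which $\T$ is trivial. If $X \in \mathfrak{t}$ is non-zero and $\exp X$ is the identity, then $X(p)=0$, and $\nabla X(p)$ is a non-zero skew-symmetric endomorphism whose exponential is the identity. Hence $|\hat X| \geq 2\pi$ over $p$.

Apply Theorem \ref{thm:C} at $p$, with $\delta = \frac12$ and $R=1$. Let $t \notin \mathcal{B}$ and $u \in \pi^{-1}(p)$. By the previous paragraph, every loop at $u$ of length at most $\varepsilon$ has $X=0$. It is therefore contractible through loops of length at most $4\varepsilon<2r_0$. Such a contraction lifts through the exponential map of $P$, so the loop is not a non-constant geodesic. Thus the injectivity radius of $P$ at $u$ is at least $\varepsilon/2$, and the unit ball of $P$ at $u$ has volume at least $C^{-1}$.

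The map $\pi$ is a Riemannian submersion whose fibers have a fixed volume. Hence the unit ball of $\bar g(t)$ at $p$ also has volume at least $C^{-1}$. Since the complement of $\mathcal{B}$ is unbounded, Lemma \ref{lem:standard} iii) shows that the solution is $\kappa(n,\Lambda)$-non-collapsed.
\end{proof}

\section{Splitting of Euclidean factors} \label{sect:splitting}

\subsection{Non-compact isometry groups and parallel fields} \label{subsect:parallel} \hfill \par

We still assume that $M$ is simply connected. Fix $p \in M$, apply Theorem \ref{thm:C} with $\delta = \frac12$, and choose times $t_i \to -\infty$ outside $\mathcal{B}$. Set $r_i \coloneqq \sqrt{|t_i|}$ and $\bar g_i \coloneqq \bar g(t_i)$. For a Killing field $X$, define
$$
J_t(X) \coloneqq \big(|X|_{g(t)}^2 + |t|\,|\nabla X|_{g(t)}^2\big)^{1/2} \, .
$$
This function equals $\sqrt{|t|}\,|\hat X|$, computed in the frame bundle of $\bar g(t)$. So \eqref{eq:dw} gives
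\begin{equation} \label{eq:Jgrowth}
J_t(X)(x) \leq e^{Cd_t(x,y)/\sqrt{|t|}}\,J_t(X)(y) \, .
\end{equation}

\begin{lemma} \label{lem:pigeonhole}
There is $N_0 = N_0(n,\Lambda)$ such that, if $\phi_0,\dots,\phi_{N_0} \in \I$ satisfy $d_{-1}(p,\phi_jp) \leq r_i$, then $\phi_j^{-1}\phi_k = \exp X$ for some $j \neq k$ and some Killing field with $J_{t_i}(X)(p) \leq r_i$. In particular, $\I$ has at most $N_0$ connected components.
\end{lemma}

\begin{proof}
By \eqref{eq:distortion}, the points $\phi_jp$ lie within $\bar g_i$-distance $1+C_0$ of $p$. Let $u$ be a frame at $p$. If $N_0$ is large, two of the frames $\phi_ju$ are at distance less than $\varepsilon(n,\Lambda,\frac12,1)$, and Theorem \ref{thm:C} applies. The last claim holds because any $N_0+1$ isometries satisfy the hypothesis for large $i$.
\end{proof}

A Killing field satisfies $\Delta X = -\Ric(X)$. Hence its dual $1$-form solves the Hodge heat equation along the flow, and so does the differential of this form. Consequently,
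\begin{equation} \label{eq:Killingheat}
(\partial_t-\Delta)|X|^2 = -2|\nabla X|^2 \, , \qquad (\partial_t-\Delta)|\nabla X|^2 \leq \frac{C}{|t|}|\nabla X|^2 \, .
\end{equation}
We consider two quadratic forms on the space of Killing fields:
$$
Q_t(X) \coloneqq \int |X|_{g(t)}^2\,d\nu_t \, , \qquad Q_t^\perp(X) \coloneqq \min_{Z \in \mathfrak{t}}Q_t(X+Z) \, .
$$
By \eqref{eq:conj}, \eqref{eq:Jgrowth} and Lemma \ref{lem:standard} i),
\begin{equation} \label{eq:Q}
\frac{d}{dt}Q_t(X) = -2\int|\nabla X|^2\,d\nu_t \, , \qquad Q_t(X) \leq C\,J_t(X)(p)^2 \, .
\end{equation}
In particular, both forms are non-decreasing as $t$ decreases.

\begin{proposition} \label{prop:parallel}
If $\I_0$ is non-compact, then there is a non-zero vector field that is $g(t)$-parallel for all $t$.
\end{proposition}

\begin{proof}
We find a Killing field that is asymptotically parallel as $t \to -\infty$, and then show that its orbit through $p$ is almost minimizing at the times $t_i$. The distortion estimate then prevents the field from being shorter at time $-1$. \smallskip

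\noindent{\it Step 1: There is a Killing field $X$ such that $Q_t(X)$ and $Q_t^\perp(X)$ both tend to $1$ as $t \to -\infty$.}

Fix a complement $\mathfrak{c}$ of $\mathfrak{t}$ in ${\rm Lie}(\I_0)$ and a norm on it. Note that $\mathfrak{c} \neq 0$. Suppose that $Q_t^\perp(X) \to \infty$ for every non-zero $X \in \mathfrak{c}$. By monotonicity, the divergence is uniform on the unit sphere.

The orbit $\I_0 \cdot p$ is connected and unbounded, so we can choose $\phi_0, \dots, \phi_{N_0} \in \I_0$ with $d_{-1}(p,\phi_jp) = jr_i/N_0$. By Lemma \ref{lem:pigeonhole} and \eqref{eq:Q}, there are Killing fields $X_i$ with
$$
Q_{t_i}^\perp(X_i) \leq Cr_i^2 \, , \qquad d_{-1}(p,\exp(X_i)p) \geq r_i/N_0 \, .
$$
Write $X_i = X_i' + Z_i$ with $X_i' \in \mathfrak{c}$ and $Z_i \in \mathfrak{t}$. By the first inequality, the norm of $X_i'$ is $o(r_i)$. Since $Z_i$ is central,
$$
d_{-1}(p,\exp(X_i)p) \leq |X_i'(p)|_{g(-1)} + {\rm diam}_{g(-1)}(\T \cdot p) = o(r_i) \, .
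$$
This contradicts the second inequality.

Therefore some non-zero $X' \in \mathfrak{c}$ has $Q_t^\perp(X')$ bounded. As $Q_t$ is positive definite for $t<-1$, we may scale $X'$ so that $Q_t^\perp(X') \to 1$. The minimizer $X_t$ of $Q_t$ in $X'+\mathfrak{t}$ satisfies $Q_s(X_t) \leq 1$ for all $s \geq t$. Hence the fields $X_t$ subconverge, as $t \to -\infty$, to some $X \in X'+\mathfrak{t}$ with $Q_s^\perp(X') \leq Q_s(X) \leq 1$ for all $s$. This is the required field. \smallskip

\noindent{\it Step 2: Let $\alpha_i \coloneqq r_i^{-1}g(t_i)(X,\cdot)$. With respect to $\bar g_i$, and uniformly on $B_{\bar g_i}(p,R)$ for each $R$, we have}
\begin{equation} \label{eq:alpha}
|\alpha_i| \to 1 \, , \qquad |d\alpha_i| \to 0 \, , \qquad \sup_{Z \in \mathfrak{t} \setminus \{0\}} |\alpha_i(Z)|/|\hat Z| \to 0 \, .
\end{equation}

By \eqref{eq:Q} and Step 1, $\int_{4t}^{2t}\int|\nabla X|^2\,d\nu_s\,ds \to 0$ as $t \to -\infty$. Thus \eqref{eq:Killingheat} and Lemma \ref{lem:standard} ii) give
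$$
|X|^2 \leq C(R) \, , \qquad |t|\,|\nabla X|^2 \to 0 \qquad \text{on } B_t(p,R\sqrt{|t|}) \, .
$$
This proves the second claim. It also shows that the oscillation of $|X|^2$ on these balls tends to zero, and that $J_t(X)(p)$ is bounded. By \eqref{eq:Jgrowth} and Lemma \ref{lem:standard} i), the complements of these balls contribute uniformly little to $Q_t(X)$ when $R$ is large. Hence $|X|^2(p,t) - Q_t(X) \to 0$, which proves the first claim.

Now let $Z \in \mathfrak{t}$ with $J_t(Z)(p)=1$. Since $X$ and $Z$ are commuting Killing fields, $\nabla_v\langle X,Z\rangle = 2\langle\nabla_vX,Z\rangle$. Therefore the same argument shows that $\langle X,Z\rangle - \int\langle X,Z\rangle\,d\nu_t \to 0$ on $B_t(p,R\sqrt{|t|})$, uniformly in $Z$. Moreover,
$$
\Big(\int\langle X,Z\rangle\,d\nu_t\Big)^2 \leq \big(Q_t(X) - Q_t^\perp(X)\big)\,Q_t(Z) \to 0 \, .
$$
Together with \eqref{eq:Jgrowth}, this proves the third claim. \smallskip

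\noindent{\it Step 3: Fix $R'>0$ and set $U_i \coloneqq B_{\bar g_i}(p,R')$. If $c_i$ are loops of bounded $\bar g_i$-length that are contractible in $U_i$, then $\int_{c_i}\alpha_i \to 0$.}

We first treat short loops, contractible or not. Let $\varepsilon \coloneqq \varepsilon(n,\Lambda,\frac12,R')$. There is $j_0$ such that every $a \in \On$ has a power $a^j$, with $1 \leq j \leq j_0$, within distance $\varepsilon/2$ of the identity. Set $\rho \coloneqq \varepsilon/(2j_0)$, and let $c$ be a loop of length at most $\rho$ based in $U_i$. For some $j \leq j_0$, a horizontal lift of $c^j$ can be closed up by a vertical arc to a loop of length at most $\varepsilon$. By Theorem \ref{thm:C}, this loop is homotopic to a closed orbit of some $Z \in \mathfrak{t}$ with $|\hat Z| \leq 1$ along the orbit. The homotopy has bounded area and lies over $B_{\bar g_i}(p,R'+2)$. By Stokes' Theorem and \eqref{eq:alpha}, $\int_c\alpha_i \to 0$ uniformly over all such loops $c$.

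Next, choose a maximal $\rho/20$-separated subset of $U_i$. Let $\Sigma_i$ be the simplicial complex whose simplices are its subsets of diameter at most $\rho/4$. The number of vertices is bounded. Integrating $\alpha_i$ along a minimizing geodesic for each edge defines a $1$-cochain $a_i$. Its coboundary tends to zero, because the triangles have perimeter less than $\rho$.

Divide $c_i$ into a bounded number of arcs of length at most $\rho/20$, and move the division points to nearest vertices. This gives a $1$-cycle $z_i$ with a bounded number of edges. Each arc differs from the corresponding edge by a loop of length less than $\rho$, so $\int_{c_i}\alpha_i - a_i(z_i) \to 0$. The cycle $z_i$ is a boundary: to see this, triangulate a contraction of $c_i$ in $U_i$ finely, and move its vertices to nearest vertices of $\Sigma_i$.

Up to isomorphism, there are only finitely many pairs $(\Sigma_i,z_i)$. Hence $z_i$ bounds a $2$-chain with bounded coefficients, and so $a_i(z_i) \to 0$. \smallskip

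\noindent{\it Step 4: The field $X$ is parallel.}

Let $a \coloneqq |X(p)|_{g(-1)}$, so that $a^2 = Q_{-1}(X) \leq 1$. Fix $R>0$ and take $R' \coloneqq R+2C_0+2$ in Step 3. By \eqref{eq:distortion}, $U_i$ contains the closure of $B_t(p,(R+C_0+1)r_i)$ for every $t \in [t_i,-1]$. Consider the orbit
$$
\gamma_i(s) \coloneqq \exp(sX)p \, , \qquad 0 \leq s \leq Rr_i \, .
$$
Its $g(-1)$-length is $aRr_i$, so it lies in $U_i$. By Step 2, both its $\bar g_i$-length and $\int_{\gamma_i}\alpha_i$ tend to $R$.

Let $\ell(t)$ be the infimum of the $g(t)$-lengths of the paths that are homotopic to $\gamma_i$ in $U_i$, with fixed endpoints. This function is Lipschitz on $[t_i,-1]$. As long as $\ell(t)<(R+C_0+1)r_i$, a minimizing sequence stays in a compact subset of $U_i$. The infimum is then attained by a geodesic, to which \eqref{eq:secondvar} applies. Integrating backward from $t=-1$, we get $\ell(t) \leq aRr_i + C_0\sqrt{|t|}$. By continuity, this estimate persists down to $t_i$.

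Thus $\gamma_i$ is homotopic in $U_i$ to a path $\gamma_i'$ of $\bar g_i$-length at most $aR+C_0$. By Step 3 and \eqref{eq:alpha},
$$
R = \lim_{i \to \infty}\int_{\gamma_i}\alpha_i = \lim_{i \to \infty}\int_{\gamma_i'}\alpha_i \leq aR + C_0 \, .
$$
Since $R$ is arbitrary, $a=1$. Hence $Q_t(X)$ is constant, and \eqref{eq:Q} gives $\nabla X = 0$ for all $t$.
\end{proof}

\subsection{Solutions with arbitrary fundamental group} \hfill \par

We now drop the assumption that $M$ is simply connected. We use the theorems of Jordan and Bieberbach in the following form \cite[Sections 4.1 and 4.2]{Thu97}. A discrete group of isometries of $\R^m$ is finitely generated and has an abelian subgroup of index bounded in terms of $m$. It also has a free abelian subgroup of finite index that preserves an affine subspace and acts faithfully on it as a lattice of translations.

\begin{proof}[Proof of Theorem \ref{thm:D}]
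Lift the solution to the universal cover $\widetilde M$. If its isometry group is non-compact, then so is the identity component, by Lemma \ref{lem:pigeonhole}. Proposition \ref{prop:parallel} then gives a parallel field $X$. Since $\Ric(X)=0$, the dual $1$-form of $X$ does not depend on time. Hence the de Rham theorem splits off a line, simultaneously for all $t$. The other factor again satisfies \eqref{eq:typeI}. By induction, $\widetilde M = M' \times \R^k$, where $\Isom(M')$ is compact. By Lemma \ref{lem:pigeonhole}, this group has at most $C$ components.

As $M'$ has no Euclidean factor, $\pi_1(M)$ is a discrete subgroup of $\Isom(M') \times \Isom(\R^k)$. There are finitely many compact, connected Lie groups of dimension at most $N$, so the identity component of $\Isom(M')$ embeds in $\mathsf{O}(m)$ for some $m=m(n)$. Therefore a subgroup of $\pi_1(M)$ of index at most $C$ is a discrete group of isometries of $\R^{m+k}$. The claims about $\pi_1(M)$ follow. If $M$ is compact, then the compact group $\Isom(M')$ acts cocompactly on $M'$, and so $M'$ is compact.
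\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\pi_1(M)$ is finite, then $\widetilde M$ is a finite cover and the lifted solution is still collapsed. Its central torus is non-trivial by Theorem \ref{thm:B}.

If $\pi_1(M)$ is infinite, then by Theorem \ref{thm:D} it has a non-trivial free abelian subgroup $\Gamma$ of finite index. Since $\Isom(M')$ is compact, $\Gamma$ projects injectively onto a discrete subgroup of $\Isom(\R^k)$. After passing to a subgroup of finite index and moving the origin, we may assume that
$$
\Gamma \subset \Isom(M') \times \mathsf{O}(W^\perp) \times W \, ,
$$
where $W \subset \R^k$ is a non-zero subspace and $\Gamma$ projects onto a lattice in $W$. The closure $\mathsf{S}$ of the projection of $\Gamma$ to the first two factors is compact and abelian. Passing to finite index once more, we may assume that $\mathsf{S}$ is connected. Then $(\mathsf{S} \times W)/\Gamma$ is a torus of positive dimension. It acts effectively on $\widetilde M/\Gamma$ and preserves $g(t)$ for all $t$.
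\end{proof}

\section{Applications and examples} \label{sect:examples}

By Theorem \ref{thm:B}, every fixed point theorem for torus actions yields a non-collapsing theorem.

\begin{corollary} \label{cor:noncollapsed}
A Type I ancient solution on a simply connected manifold $M$ is $\kappa(n,\Lambda)$-non-collapsed in each of the following cases:
\begin{itemize}
\item[i)] its isometry group is discrete or semisimple;
\item[ii)] $H_*(M;\mathbb{Z})$ is finitely generated and $\chi(M) \neq 0$, for instance if $M$ is contractible;
\item[iii)] $M$ is compact and $g(-1)$ is K\"ahler.
\end{itemize}
\end{corollary}

\begin{proof}
In case i), $\T$ is trivial. In case ii), the action has finitely many orbit types, and its fixed point set has Euler characteristic $\chi(M)$ \cite[Sections III.10 and IV.10]{Br72}. In case iii), $\T$ preserves the K\"ahler form, since this form is harmonic. The action is Hamiltonian because $b_1(M)=0$, and a maximum point of a generic component of the moment map is a fixed point.
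\end{proof}

In all these cases, the solution has a gradient shrinking soliton as a blow-down limit, by \cite{Nab10}. Theorem \ref{thm:B} also has content for self-similar solutions.

\begin{corollary} \label{cor:Einstein}
Consider the closed, simply connected Einstein $n$-manifolds with $\Ric = \frac12g$ and $|\Rm| \leq \Lambda$ whose central torus is trivial or has a fixed point. Their volumes are bounded below by a positive constant depending only on $n$ and $\Lambda$, and they fall into finitely many diffeomorphism types.
\end{corollary}

\begin{proof}
The solution $g(t) = |t|g$ satisfies \eqref{eq:typeI}, so Theorem \ref{thm:B} gives the volume bound. The diameter is bounded by Myers' Theorem, and Cheeger's Finiteness Theorem applies.
\end{proof}

We conclude with examples that illustrate the hypotheses.

\begin{example}
The $\mathsf{U}(m+1)$-invariant Type I solutions on $S^{2m+1}$ of \cite{BKN12} collapse along the Hopf fibers. These are the orbits of the center of $\mathsf{U}(m+1)$, in accordance with Theorem \ref{thm:C}. The Einstein metrics of Wang and Ziller on circle bundles \cite{WZ90} include sequences that collapse with bounded curvature. Hence the assumption on the central torus cannot be removed from Corollary \ref{cor:Einstein}.
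\end{example}

\begin{example}
A closed flat manifold with $b_1=0$ is a static, collapsed Type I solution without Killing fields. Thus the finite cover in Theorem \ref{thm:A} is needed.
\end{example}

\begin{example}
There are complete, simply connected, Ricci-flat $4$-manifolds with holonomy $\mathsf{SU}(2)$ that converge exponentially fast to a flat cylinder $[0,\infty) \times T^3$ \cite{Hei12}. They are static, collapsed ancient solutions with bounded curvature. A Killing field $X$ on such a manifold is asymptotic to one of the cylinder, so $|X|^2$ is a bounded subharmonic function. Since the volume growth is linear, $|X|^2$ is constant. Then $X$ is parallel, and therefore zero. Thus Theorem \ref{thm:A} fails without the Type I bound.
\end{example}

\appendix

\section{Proof of Lemma \ref{lem:standard}} \label{sect:appendix}

\noindent{\it Proof of i).} Let $\rho(\cdot,s) \coloneqq (d_s(p,\cdot)^2 + |s|)^{1/2}$. Then $|\nabla\rho| \leq 1$, and $(\partial_s-\Delta)\rho \geq -C|s|^{-1/2}$ in the barrier sense. This follows from \cite[Lemma 8.3]{Per02} where $d_s(p,\cdot) \geq \sqrt{|s|}$, and from Laplacian comparison elsewhere. Therefore, with $b \coloneqq a/\sqrt{|t|}$, the function
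$$
f(\cdot,s) \coloneqq \exp\big(b\rho - 2Cb\sqrt{|s|} - b^2|s|\big)
$$
is a positive supersolution of the heat equation. Hence $\int f\,d\nu_t \leq f(p,-1) \leq e^a$. On the other hand, $f(\cdot,t) \geq e^{-2Ca-a^2}e^{b\,d_t(p,\cdot)}$, and the claim follows. \medskip

\noindent{\it Proof of ii).} Let $v$ be the solution of the heat equation obtained from $f(\cdot,s)$ by means of the heat kernel. By the maximum principle, $f(\cdot,t) \leq 4^av(\cdot,t)$. By i), the measure $\nu_{t/2}$ gives mass at least $\frac12$ to $B_{t/2}(p,C\sqrt{|t|})$. Since $\int v\,d\nu_{t/2} = \int f\,d\nu_s$, this ball contains a point $y$ with $v(y,t/2) \leq 2\int f\,d\nu_s$. We apply the parabolic Harnack inequality on a chain of at most $C(R)$ tangent balls. This gives $v(x,t) \leq C(R)\,v(y,t/2)$ for all $x \in B_t(p,R\sqrt{|t|})$. \medskip

\noindent{\it Proof of iii).} Fix a point $(x,t)$, and let $y \in B_{t_i}(p,\sqrt{|t_i|})$. For $i$ large, \eqref{eq:distortion} gives $d_{t_i}(x,y) \leq C\sqrt{|t_i|}$. Consider the path that stays at $x$ from time $t$ back to time $t_i/2$, and then runs to $(y,t_i)$ along a minimizing $g(t_i)$-geodesic with constant speed. By \eqref{eq:typeI}, its $\mathcal{L}$-length is at most $C\sqrt{|t_i|}$. So the reduced distance from $(x,t)$ to $(y,t_i)$ is at most $C$, and the reduced volume based at $(x,t)$ is at least $v/C$ at time $t_i$. By monotonicity, the same bound holds at all times before $t$. By Perelman's argument \cite[Section 7.3]{Per02}, such a bound implies $\kappa(n,\Lambda,v)$-non-collapsing at $(x,t)$ on all scales. \qed

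\end{document}
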